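# Interface fluctuations in Glauber–Kawasaki dynamics with polynomial reaction rates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a flat interface of Glauber + Kawasaki dynamics on the $d$-dimensional discrete torus of side $N$, with exchanges sped up by $N^2$ and spin flips by $K=K_N\to\infty$. Funaki, Landim and Sethuraman found a Gaussian limit for the density fluctuations near the interface when $d\le2$ and $K\le\delta\sqrt{\log N}$. We show that in these dimensions their limit holds if and only if $K=o(N^{2d/3})$.

We also identify the fluctuations for all $K\le N^{2-\kappa}$, where $\kappa>0$ is arbitrary. At the threshold, the limit field is an explicit non-Gaussian one. Beyond it, the position of the interface still converges to a Brownian motion in $d=1$, and to the solution of the stochastic heat equation in $d=2$. In every dimension $d\ge3$, we prove the Gaussian limit for $K$ up to a small power of $N$, centering by the mean when $d\geq4$.

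## 1. Introduction

In Glauber + Kawasaki dynamics, neighboring spins are exchanged at rate $N^2$, and single spins flip at rates of order $K$. For fixed $K$, the density follows a reaction–diffusion equation [DFL]. If the reaction is bistable and balanced and $K$ diverges slowly, two phases form, and the layer of width $K^{-1/2}$ between them moves by mean curvature [FT]. A flat layer is then at rest, and its fluctuations are the leading effect.

These fluctuations were identified by Funaki, Landim and Sethuraman [FLS] for $d\le 2$ and $K\le\delta\sqrt{\log N}$. The density field converges to $\mathbf e(\vartheta)Z_t(\theta)$, where $\mathbf e$ is the normalized derivative of the standing wave and $Z$ solves the stochastic heat equation along the interface. To our knowledge, this is the best earlier result for the particle system. Its proof uses the relative entropy method of [JM], whose cost is exponential in a power of $K$; see [LS] for recent progress on that method. For one-dimensional stochastic PDEs, Brownian motion of the layer goes back to [F95, BDP]. Funaki [F24] studied an SPDE model of the present problem, and discussed heuristically nonlinear limits at $K=N^{2d/7}$ and $K=N^{2d/5}$.

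The purpose of this article is to treat, in $d\le2$, all the powers $K=N^b$, $0<b<2$, a range raised in the introduction of [FLS]. The relevant parameter is
$$\alpha_N=K^{3/4}N^{-d/2},$$
which is the displacement of the layer divided by its width. We show that the density is close to the standing wave translated by a multiple of $\alpha_NZ$. The field is therefore linear in $Z$ exactly when $\alpha_N\to0$. In particular, for the rates considered here, no nonlinear term appears at $N^{2d/7}$ or $N^{2d/5}$.

The proof does not use entropy. We first show that the conditional mean of the configuration a short time ahead solves a stochastic Allen–Cahn equation, up to a small error. This Boltzmann–Gibbs principle holds from every configuration. It rests on duality and on a comparison with product measures, in the tradition of [DFL, DP], and it suffices when $K$ is a small power of $N$.

For larger $K$ the errors accumulate. We then define a height function by an orthogonality condition, as in [BDP], and show by induction on time scales that the error in its heat equation is forgotten at the diffusive rate. This error is odd under a point reflection combined with a spin flip. To exploit the symmetry, we need a sharp bound on the probability that two ordered interfaces fail to merge. We obtain it by forcing the area between them to fluctuate, an idea from the study of mixing times [La, CLL]. The coupling that does so breaks the order for a short time, and the order is restored by a matching argument adapted from [BT].

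We use the attractiveness and the spin-flip symmetry of the rates (2.1), for which the results of [FLS] are stated. General balanced rates, to which the method of [FLS] also applies, are not treated. The optimal range of $K$ in $d\ge3$ remains open.

Section 2 contains the results. The Boltzmann–Gibbs principle is proved in Section 3 and applied to small $K$ in Section 4. Sections 5, 6 and 7 contain the height function, the couplings and the induction. Section 8 completes the proofs, and the Appendix collects facts on the reaction–diffusion equation.

## 2. Notation and results

### The model

For $\eta\in\{0,1\}^{\mathbb T_N^d}$, let $\sigma_x=2\eta_x-1$. The process $\eta(t)$ has generator
$$L_Nf=N^2\sum_{x}\sum_{j=1}^d[f(\eta^{x,x+e_j})-f(\eta)]+K\sum_xc_x\,[f(\eta^x)-f(\eta)],$$
where $\eta^{x,y}$ and $\eta^x$ result from an exchange and a flip, and
$$c_x=1-\gamma\sigma_x(\sigma_{x-e_1}+\sigma_{x+e_1})+\gamma^2\sigma_{x-e_1}\sigma_{x+e_1},\qquad \tfrac12<\gamma<1. \tag{2.1}$$
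Let $V'(\rho)=-(2\gamma-1)(2\rho-1)+\gamma^2(2\rho-1)^3$. Its stable zeros $\rho_\pm$ lie in $(0,1)$.

Denote by $\phi$ the decreasing solution of $\phi''=V'(\phi)$ on $\mathbb R$ joining $\rho_+$ to $\rho_-$, with $\phi(0)=1/2$. Denote by $\rho^K$ the solution on $\sqrt K\,\mathbb T$ which takes the value $1/2$ exactly twice, and crosses it downward at $0$. The process starts from the product measure $\nu^N$ with means $\rho^K(x_1\sqrt K/N)$. Throughout, $K\to\infty$ and $T\geq1$ is fixed.

### Density fluctuations

Let $Ax=(x_1\sqrt K/N,x_2/N,\dots,x_d/N)$, with $x_1\in[-N/2,N/2)$. For $F\in C_c^\infty(\mathbb R\times\mathbb T^{d-1})$, let $\widehat F(Ax)$ be the average of $F$ over $A(x+[-\frac12,\frac12]^d)$. As in [FLS], set
$$X_t^N(F)=\frac1{N^{d/2}K^{1/4}}\sum_x\widehat F(Ax)\big[\eta_x(t)-\rho^K(x_1\sqrt K/N)\big].$$
Let $\hat c(\rho)$ be the mean of $c_0$ under the Bernoulli measure of density $\rho$, and put
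$$\mathbf e=\frac{\phi'}{\|\phi'\|_2},\qquad \varpi=\int_{\mathbb R}\big\{2\phi(1-\phi)(\mathbf e')^2+\hat c(\phi)\mathbf e^2\big\},\qquad \langle F\rangle(\theta)=\int F(\vartheta,\theta)\mathbf e(\vartheta)\,d\vartheta .$$
Let $Z$ solve $\partial_tZ=\Delta Z+\sqrt\varpi\,\xi$ on $\mathbb T^{d-1}$ with $Z_0=0$, where $\xi$ is a space-time white noise. For $d=1$, $Z$ is $\sqrt\varpi$ times a Brownian motion. Convergence of fields means joint convergence in law for finitely many times in $[0,T]$ and finitely many test functions.

**Theorem 2.1.** *Let $d\le2$.*

*(a) If $K=o(N^{2d/3})$, then $X^N_t(F)$ converges to $Z_t(\langle F\rangle)$.*

*(b) If $\alpha_N\to\alpha\in(0,\infty)$, then $X_t^N(F)$ converges to*
$$\frac1\alpha\int F(\vartheta,\theta)\Big[\phi\Big(\vartheta+\frac{\alpha Z_t(\theta)}{\|\phi'\|_2}\Big)-\phi(\vartheta)\Big]d\vartheta\, d\theta .$$

Since $|X_t^N(F)|\le\|F\|_1/\alpha_N$, a nondegenerate Gaussian limit requires $\alpha_N\to0$. The condition in (a) is therefore necessary. If $\alpha_N\to\infty$ the field vanishes, and the fluctuations are described by the next result.

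**Theorem 2.2.** *Let $d\le2$ and $N^\kappa\le K\le N^{2-\kappa}$ for some $\kappa>0$. There are functions $\zeta_t^N\in C(\mathbb T^{d-1})$, determined by $\eta(t)$, such that $\zeta^N$ converges in law to $Z/\|\phi'\|_2$ in $D([0,T],C(\mathbb T^{d-1}))$. Moreover, for each $t\le T$,*
$$\frac1{\alpha_N\wedge1}\max_Q\Big|\frac1{|Q|}\sum_{x\in Q}\Big[\eta_x(t)-\phi\Big(\frac{x_1\sqrt K}N+\alpha_N\zeta_t^N\Big(\frac{x'}N\Big)\Big)\Big]\Big|\longrightarrow0$$
*in probability. Here $x=(x_1,x')$, and $Q$ ranges over the lattice cubes of side $\lfloor N/\sqrt K\rfloor$ in $\{|x_1|\le N/4\}$.*

**Theorem 2.3.** *For every $d\ge1$ there is $\kappa_d>0$ such that, if $K\le N^{\kappa_d}$, then $X_t^N(F)-\mathbb E X_t^N(F)$ converges to $Z_t(\langle F\rangle)$. If $d\le3$, then also $\mathbb EX^N_t(F)\to0$.*

### Units and conventions

Put $L=\sqrt K$ and $\varepsilon=\sqrt K/N$. In all three theorems, $N$ is at most a fixed power of $1/\varepsilon$. We place the spins on $\Lambda=\varepsilon\mathbb T_N^d$, a torus of side $L$. We write $\sigma_t$ for the process with generator $\mathcal L=L_N/K$, semigroup $P_t$ and filtration $\mathcal F_t$. The time horizon is now $TL^2$.

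Scalar products and norms on a lattice are Riemann sums, and $\nabla,\Delta$ are difference operators of mesh $\varepsilon$. We write $\Gamma(F)=\mathcal LF^2-2F\mathcal LF$, and $\Gamma(F,G)$ for its polarization. Set
$$s=\varepsilon^{d/2},\qquad b=\varepsilon^{d\wedge2},\qquad\tau=\varepsilon^a,\qquad\bar s=\varepsilon^{(d\wedge3)/2}\tau^{-2},\qquad\mathfrak n=\lceil\log(1/\varepsilon)\rceil ,$$
where $a>0$ is any constant that is small enough in terms of $d$.

A quantity is *negligible* if it is $O(\varepsilon^M)$ for every $M$. Negligible additive errors are usually omitted. An event holds *w.o.p.* (with overwhelming probability) if its complement has negligible probability. A *slack* is a deterministic sequence $1\le\lambda=\varepsilon^{-o(1)}$.

Adapting the notation of [EKY], we write $X\prec Y$, $Y\succ X$ or $X=O_\prec(Y)$ if, for all $\iota,M>0$ and large $N$,
$$\mathbb P\big[|X|>\varepsilon^{-\iota}Y+\varepsilon^M\big]\le\varepsilon^M,$$
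uniformly in the parameters. By a diagonal argument, $\varepsilon^{-\iota}$ may be replaced by a slack. Our variables are bounded by powers of $N$. Hence $\prec$ passes to expectations, to integrals, and to maxima over polynomially many indices. Suprema in time are handled on a polynomially fine grid, since w.o.p. at most $\mathfrak n$ jumps occur between consecutive grid points.

## 3. Boltzmann–Gibbs principle

With $x^\pm=x\pm\varepsilon e_1$, we have $\mathcal L\sigma_x=(\Delta\sigma+g(\sigma))_x$, where
$$g(u)_x=-2u_x+2\gamma(u_{x^-}+u_{x^+})-2\gamma^2u_{x^-}u_xu_{x^+}.$$
The flow $\Phi_t$ of $\dot u=\Delta u+g(u)$ preserves $[-1,1]^\Lambda$ and its order. For $u\in[-1,1]^\Lambda$, let $\nu_u$ be the product measure with means $u$. Put $m_t(u)=\mathbb E_{\nu_u}\sigma_t$ and $J_t=Dm_t$. Functions of configurations are identified with their multilinear extensions.

**Theorem 3.1** (Boltzmann–Gibbs principle). *The field $u_t=m_\tau(\sigma_t)$ satisfies*
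$$du_t=[\Delta u_t+g(u_t)+\beta(\sigma_t)]\,dt+dM_t, \tag{3.1}$$
*where $M$ is a martingale. Uniformly over all configurations:*

*(a) $\|\beta(\sigma)\|_\infty\prec b/\tau$ and $\|\beta(\sigma')-\beta(\sigma)\|_1\prec(b/\tau)\|\sigma'-\sigma\|_1$;*

*(b) $\Gamma(\langle f,m_\tau\rangle-\langle f,\cdot\rangle)\prec s^2\tau\|f\|_{H^2}^2$;*

*(c) $\big\|\int_{t'}^te^{(t-r)\Delta}dM_r\big\|_\infty\prec\bar s$ when $t-t'$ is bounded.*

Part (b) will be used together with the formula
$$\Gamma(\langle f,\cdot\rangle)(\sigma)=s^2\sum_j\big\langle(\nabla_jf)^2,(\sigma_{\cdot+\varepsilon e_j}-\sigma)^2\big\rangle+4s^2\langle f^2,c_\cdot\rangle. \tag{3.2}$$

**Graphical construction.** Bonds carry Poisson stirring marks of rate $\varepsilon^{-2}$. Each site $x$ carries reaction marks, which replace its spin by:

- a fair coin, at rate $2(1-\gamma)^2$ (a *refresh*);
- the spin at $x^-$, or the spin at $x^+$, at rate $2\gamma(1-\gamma)$ each;
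- the majority of the spins at $x^-,x,x^+$, at rate $4\gamma^2$.

This reproduces (2.1), and copies driven by common marks stay ordered. A *label* is a trajectory of the stirring. It is *untouched* as long as no reaction mark falls on the site it occupies.

We use Liggett's inequality [Li, Proposition VIII.1.7] in the following form. Under stirring from a deterministic set, the probability that given sites are all occupied is at most the product of the individual probabilities. The same holds for empty sites. In particular, Chernoff bounds apply to occupation counts.

Tracing the marks backward from $(t,x)$ gives the set $\mathcal D^x_t$ of initial sites on which $\sigma_t(x)$ may depend. This set moves by stirring and branches to neighbors at bounded rate, so its size is dominated by a Yule process. Now $J_t(x,y)$ is the probability that a flip at $y$ changes $\sigma_t(x)$. Therefore
$$e^{-Ct}p_t(x,y)\le J_t(x,y)\le\mathbb P[y\in\mathcal D_t^x]\le e^{Ct}\tilde p_t(x,y). \tag{3.3}$$
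Here $p_t$ is the transition probability of a label, and $\tilde p_t$ is that of a walk whose rates in the directions $\pm e_1$ are larger by a constant. The lower bound comes from an untouched label. Up to negligible errors, $m_\tau(\sigma)_x$ and $\beta(\sigma)_x$ depend only on the spins within distance $o(1)$ of $x$.

**Lemma 3.2.** *Let $b_t=b\wedge\varepsilon\sqrt t$. Uniformly in $u$, $t\le1$ and $1\le p\le\infty$,*
$$\|m_t-\Phi_t\|_\infty+\|J_t-D\Phi_t\|_{p\to p}\prec b_t,\qquad \big\|x\mapsto\partial_x\partial_{x+\varepsilon e_j}\langle f,m_t\rangle\big\|_2\prec\varepsilon^db_t\|f\|_2 .$$
*Let $\varphi_x$ be the translates of a fixed multilinear cylinder function. Then the field $\mathbb E_{\nu_u}\varphi_x(\sigma_\tau)-\varphi_x(\Phi_\tau u)$ is $O_\prec(b/\tau)$ in sup norm, and so is its Jacobian in the norms $\|\cdot\|_{p\to p}$.*

*Proof.* For multilinear $F$,
$$E_{\nu_u}[\mathcal LF]=DF(u)[\Delta u+g(u)]+\sum_Aq_A(u)\,\partial_AF(u),$$
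where each $A$ is a bond or a triple $\{x^-,x,x^+\}$. Indeed, Taylor's formula shows that an exchange on $\{x,y\}$ contributes $-\varepsilon^{-2}(u_x-u_y)^2$ to $q_{\{x,y\}}$. A flip at $x$ gives $E_{\nu_u}[g(\sigma)_x\partial_xF(\sigma)]$. Expanding $\partial_xF$ around $u$ in the variables $\sigma_{x^\pm}$ produces the drift and bounded local polynomial contributions to $q_A$.

Let $F_t(u)=\mathbb E_{\nu_u}\varphi_x(\sigma_t)$. Differentiating $F_{t-r}(\Phi_ru)$ in $r$ gives
$$F_t(u)-\varphi_x(\Phi_tu)=\int_0^t\sum_A(q_A\,\partial_AF_{t-r})(\Phi_ru)\,dr. \tag{3.4}$$
By Duhamel's formula, $\|D\Phi_r\|_{p\to p}\le C$, while $\|\nabla\Phi_ru\|_\infty$ and $\|\nabla D\Phi_r\|_{p\to p}$ are at most $C(r+\varepsilon^2)^{-1/2}$. So the field $q_A(\Phi_ru)$ and its Jacobian are $O((r+\varepsilon^2)^{-1})$.

Let $\mathcal D_r$ be the ancestor set of the support of $\varphi_x$. For any finite set $B$, we have $|\partial_BF_r|\le C\,\mathbb P[B\subset\mathcal D_r]$. If $n_r$ is the number of neighboring pairs in $\mathcal D_r$, then
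$$\sum_{A}\sum_z\mathbb P[A\cup\{z\}\subset\mathcal D_r]\le C\,\mathbb E\big[|\mathcal D_r|\,n_r\big]\prec\mathbb E n_r .$$
By Liggett's inequality, two labels are neighbors after time $r$ with probability at most $C\pi(r)$, where $\pi(r)=(1+r/\varepsilon^2)^{-d/2}$. Conditioning on the birth time of each pair gives
$$\mathbb En_r\le C\pi(r)+C\int_0^r\pi\prec\pi(r)+b_r .$$
The term $\pi(r)$ is absent if $\varphi_x=\sigma_x$.

These bounds are translation invariant, so Young's inequality turns them into operator bounds. This proves the estimate on second derivatives. Inserting them in (3.4) and in its derivative proves the other estimates, because $\int_0^1(r+\varepsilon^2)^{-1}dr\prec1$ and $\int_0^\tau(r+\varepsilon^2)^{-1}\pi(\tau-r)\,dr\prec b/\tau$. ∎

**Lemma 3.3.** *For $t\le1$ and $F=\langle f,m_t\rangle$,*
$$\Gamma(F-\langle e^{t\Delta}f,\cdot\rangle)\prec s^2t\|f\|_2^2,\qquad\Gamma(F)\prec s^2t^{-(d+2)/2}\|f\|_1^2+s^2\varepsilon^{-2}b^2\|f\|_2^2. \tag{3.5}$$
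*If $\sigma_0$ has law $\nu_u$, then*
$$\langle f,\sigma_t-m_t(u)\rangle\prec s\|f\|_2,\qquad\langle f,m_t(\sigma_0)-m_t(u)\rangle\prec s\big\|\tilde p_t|f|\big\|_2. \tag{3.6}$$

*Proof.* An exchange on $\{x,y\}$ changes a multilinear $G$ by
$$(\sigma_y-\sigma_x)(\partial_x-\partial_y)G-(\sigma_x-\sigma_y)^2\partial_x\partial_yG .$$
We have $\partial_xF=\varepsilon^d(J_t^*f)(x)$. By Lemma 3.2, dropping the second derivatives and replacing $J_t$ by $D\Phi_t$ changes $\Gamma^{1/2}$ by $O_\prec(s\varepsilon^{-1}b_t\|f\|_2)$. Duhamel's formula gives
$$\|(D\Phi_t^*-e^{t\Delta})f\|_{H^1}\le C\sqrt t\|f\|_2,\qquad\|D\Phi_t^*f\|_{H^1}\le Ct^{-(d+2)/4}\|f\|_1 .$$
This proves (3.5).

The second bound in (3.6) follows from (3.3) and the bounded differences inequality. The martingale $r\mapsto\langle f,m_{t-r}(\sigma_r)\rangle$ has jumps at most $Cs\|f\|_2$. Its bracket is $O_\prec(s^2\|f\|_2^2)$, by (3.2), (3.5) and the bound $\int_0^1\|e^{r\Delta}f\|_{H^1}^2dr\le C\|f\|_2^2$. Bernstein's inequality for martingales now gives the first bound in (3.6). ∎

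*Proof of Theorem 3.1.* As $\mathcal L$ commutes with $P_\tau$, equation (3.1) holds with $\beta=P_\tau g-g(m_\tau)$. Part (a) follows from Lemma 3.2. Part (b) follows from (3.5) and $\|e^{\tau\Delta}f-f\|_{H^1}\le C\sqrt\tau\|f\|_{H^2}$.

For (c), apply the second bound in (3.5) to the heat kernel. The bracket is $O_\prec(s^2\tau^{-(d+2)/2}+b^3\varepsilon^{-2})=O_\prec(\bar s^2)$, and the jumps are $O(\varepsilon^d\tau^{-d/2})$. Bernstein's inequality applies again. ∎

## 4. Proof of Theorem 2.3

We prove the conclusion whenever $L\le\tau^{-10}$, which covers $K\le N^{10a}$. In this section the exponents in $L^C$ depend only on $d$. Such factors are thus arbitrarily small powers of $1/\varepsilon$ when $a$ is small.

**Stability.** Let $U_L=2\rho^K-1$, and let $\mathcal A_L$ and its ground state $\psi_0$ be as in the Appendix. The operator $\mathcal B=\Delta+Dg(U_L)$ and its adjoint have nonnegative off-diagonal entries. Both agree with $\mathcal A_L+\Delta_{x'}$ on smooth functions, up to $O(\varepsilon^2)$.

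By (A2), the function $\bar\psi=\psi_0+L^{-2}$ satisfies $\mathcal B\bar\psi\le CL^{-2}\bar\psi$ and $\mathcal B^*\bar\psi\le CL^{-2}\bar\psi$. Hence
$$\|e^{t\mathcal B}\|_{p\to p}\le CL^2,\qquad t\le TL^2,\quad p=1,\infty. \tag{4.1}$$
By (3.1), $v=u-U_L$ solves $dv=(\mathcal Bv+\mathcal N)\,dt+dM$, with $\|\mathcal N\|_\infty\prec b/\tau+\|v\|_\infty^2$. By Duhamel's formula, Theorem 3.1(c) also holds with $\mathcal B$ in place of $\Delta$. Moreover, $\|v_0\|_\infty\prec\bar s$ by (3.6) and Lemma 3.2. Sum over unit time intervals, and stop when $\|v\|_\infty$ reaches $\varepsilon^{1/3}$. Then (4.1) yields
$$\sup_{t\le TL^2}\|v_t\|_\infty\prec L^4\bar s. \tag{4.2}$$

**Mild form.** Fix $t>0$; the case $t=0$ is immediate. Let $t_1=tL^2-\tau$ and $f(x)=\widehat F(x_1,x'/L)$. Let $f_r=e^{(t_1-r)(\mathcal A_L+\Delta_{x'})}f$, where the semigroup is the continuum one. By (A2), $\|f_r\|_{H^k}^2\le C_kL^{d-1}$ for each $k$. We have
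$$2sL^{(d+1)/2}X_t^N(F)=\langle f,\sigma_{tL^2}-u_{t_1}\rangle+\langle f_0,v_0\rangle+\int_0^{t_1}\mathcal E_r(\sigma_r)\,dr+\int_0^{t_1}\langle f_r,dM_r\rangle, \tag{4.3}$$
where $\mathcal E_r=\langle f_r,\mathcal N\rangle+\langle(\partial_r+\mathcal B^*)f_r,v\rangle$.

The first term is centered, with variance $O_\prec(s^2\tau L^{d-1})$ by (3.5). The second has mean $O_\prec(bL^C)$. Its variance is $O(s^2L^{d-1})$, by (3.3) and the Efron–Stein inequality. The third is $O_\prec(L^C(b/\tau+\bar s^2))$, which is $o(s)$ if $d\le3$.

If $d\ge4$, we bound the variance of the third term instead. Take two configurations that satisfy the bound in (4.2) and differ at one site, and run them with common marks. Both evolutions keep $\|v\|_\infty\prec L^C\bar s$. Therefore
$$\|\mathcal N'-\mathcal N\|_1+|\mathcal E_r'-\mathcal E_r|\prec L^C\bar s\,\|\sigma'-\sigma\|_1$$
along these evolutions. The function $z_r=\mathbb E(u_r'-u_r)$ solves $\dot z=\mathcal Bz+\mathbb E(\mathcal N'-\mathcal N)$. Since the copies are ordered, (3.3) gives $\mathbb E\|\sigma'_r-\sigma_r\|_1\le C\|z_r\|_1$. By (4.1) and Gronwall's lemma, $\|z_r\|_1\le CL^2\varepsilon^d$.

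Thus a flip or an exchange changes $P_{r'}\mathcal E_r$ by $O_\prec(L^C\bar s\varepsilon^d)$. Consequently
$$\operatorname{Var}\mathcal E_r(\sigma_r)=\operatorname{Var}_{\nu^N}(P_r\mathcal E_r)+\int_0^r\mathbb E\,\Gamma(P_{r-r'}\mathcal E_r)(\sigma_{r'})\,dr'\prec L^C\varepsilon^{d-2}\bar s^2=L^Cs^2\varepsilon\tau^{-4}.$$
After centering, the third term is again $o(s)$ in probability.

**The martingale.** By Theorem 3.1(b), the bracket density of the last term of (4.3) equals (3.2), evaluated at $f_r$, up to $o(s^2L^{d-1})$. By Lemma 3.2 and (4.2), its conditional expectation given $\mathcal F_{r-\tau}$ is, to the same accuracy,
$$4s^2\int\big\{2\rho^K(1-\rho^K)|\nabla f_r|^2+\hat c(\rho^K)f_r^2\big\}.$$
The differences between the density and its conditional expectation are orthogonal at times more than $\tau$ apart. So their time average vanishes in $L^2$ on this scale.

Take $r=r'L^2$ with $r'<t$, and use the variables $(\vartheta,\theta)=(x_1,x'/L)$. By (A2), $f_r-\mathbf e\,e^{(t-r')\Delta_\theta}\langle F\rangle$ tends to zero in $L^2$. It is bounded in $H^2$, so it also tends to zero in $H^1$. Derivatives in $x'$ carry a factor $1/L$.

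The normalized bracket therefore converges in probability to $\varpi\int_0^t\|e^{r'\Delta_\theta}\langle F\rangle\|_2^2\,dr'$. The normalized jumps vanish. The same computation applies to linear combinations over several times and test functions, and the martingale central limit theorem completes the proof. ∎

## 5. The height function

From now on $d\le2$ and $L\ge\tau^{-10}$. Thus $b=s^2$, $\bar s=s\tau^{-2}$ and $\alpha_N=sL^{(3-d)/2}\geq s\tau^{-5}$. Let $\Lambda'=\varepsilon\mathbb T_N^{d-1}$, with Laplacian $\Delta'$ and heat semigroup $S_t$. For $d=1$, $\Lambda'$ is a single point, which we also regard as a unit interval. Put
$$s_t=s(1+t)^{(3-d)/4},\qquad U=2\phi-1 .$$

Let $\psi$ be $-U'$ times a smooth even cutoff that equals $1$ on $[-L/40,L/40]$ and is supported in $[-L/20,L/20]$. Let $\varrho$ be a smooth even probability density on $\Lambda'$, supported in $[-3,3]$ and bounded below on $[-2,2]$. For $u=m_\tau(\sigma)$, define
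$$\Psi(y,\theta)=\langle\psi(x_1-y)\varrho(x'-\theta),u\rangle .$$
The *height* $h(\theta)=h(\sigma)(\theta)$ is the zero of $\Psi(\cdot,\theta)$ in $|y|\le L/20$ if there is exactly one. Otherwise we set it to $0$.

A configuration is *$\lambda$-regular* if it and its mirror image under $x_1\mapsto\varepsilon\lfloor N/2\rfloor-x_1$ both satisfy:

1. $|u(x)-U(x_1-h(x'))|\le\lambda\bar s$ for $|x_1|\le L/3$;
2. $|h(\theta)-h(\theta')|\le\lambda s(1+|\theta-\theta'|)^{1/2}$;
3. $\|h\|_\infty\le\lambda\alpha_N$.

The mirror image accounts for the second interface on the torus. A statement about *regular* configurations is understood to hold for every slack $\lambda$, uniformly over $\lambda$-regular configurations. Slacks in its conclusion may depend on $\lambda$.

For regular $\sigma$, we have $\partial_y\Psi=-\|U'\|_2^2+O_\prec(\bar s)$ at the zero. A single flip changes $h$ by $O(\varepsilon^d)$ and preserves regularity. Also, by Lemma 3.2 and Gronwall's lemma,
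$$\Phi_t\sigma=U(x_1-h(x'))+O_\prec(\bar s),\qquad\tau\le t\le1,\quad|x_1|\le L/3. \tag{5.1}$$

Define the drift error $W=\mathcal Lh-\Delta'h$, and write $h_t=h(\sigma_t)$. With $M^h$ the Dynkin martingale of $h$,
$$h_t=S_{t-t'}h_{t'}+H_{t',t}+Y_{t',t},\qquad H_{t',t}=\int_{t'}^tS_{t-r}\,dM^h_r,\qquad Y_{t',t}=\int_{t'}^tS_{t-r}W(\sigma_r)\,dr. \tag{5.2}$$
Let $\Pi_\theta=\{|x_1|\le L/8,\ |x'-\theta|\le4\}$.

**Lemma 5.1.** *For regular $\sigma,\sigma'$:*

*(a) $W(\sigma)\prec\bar s^2$, and $W(\sigma')(\theta)-W(\sigma)(\theta)\prec\sqrt\tau\,\|\sigma'-\sigma\|_{L^1(\Pi_\theta)}$.*

*(b) $\Gamma(\langle G,h\rangle)\le Cs^2\|G\|_2^2$, with $C$ independent of the slack.*

*(c) $P_\tau\Gamma(h(\theta),h(\theta'))=s^2\mathsf c(\theta-\theta')+O_\prec(s^2\sqrt\tau\,\mathbf 1_{|\theta-\theta'|\le8})$. Here $\mathsf c$ is a deterministic, bounded, even kernel supported in $[-8,8]$, of mass $\varpi/\|\phi'\|_2^2$.*

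*Proof.* Evaluate $\Psi$ and its derivatives at the frozen point $y=h(\theta)$. Their jumps are $O(\varepsilon^d)$. Expanding the implicit function $h$ and using (3.1), we get
$$|\partial_y\Psi|\,(W-I)=\langle\psi\varrho,\Delta_1u+g(u)+\beta\rangle+\big(\Delta'\Psi+\partial_y\Psi\,\Delta'h\big). \tag{5.3}$$
Up to $O(s^4)$, the Itô term $I$ is a linear combination of $\Gamma(\Psi)$ and $\Gamma(\Psi,\partial_y\Psi)$. The coefficients are bounded, and Lipschitz as functions of $u\in L^1(\Pi_\theta)$.

Put $v=u-U(x_1-h(\theta))$, so that $v\prec\bar s$ on $\Pi_\theta$. Expand the first term of (5.3) in $v$. The constant and linear terms have coefficients $O(\varepsilon^2)$, because $U$ is stationary and $U'$ is a zero mode. Apart from $\beta$, the remaining terms are quadratic or cubic in $v$.

For the second term, apply Taylor's formula in $y$ to $\Psi(h(\theta\pm\varepsilon),\theta\pm\varepsilon)=0$. With $\nabla_\pm G=[G(\theta\pm\varepsilon)-G(\theta)]/\varepsilon$, this gives
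$$\Delta'\Psi+\partial_y\Psi\,\Delta'h=-\sum_\pm\big[\nabla_\pm\partial_y\Psi\,\nabla_\pm h+c_\pm(\nabla_\pm h)^2\big],\qquad\nabla_\pm h=c'_\pm\nabla_\pm\Psi,$$
again with bounded Lipschitz coefficients. Since $\nabla_\pm\varrho$ has mean zero, $\nabla_\pm\Psi$ and $\nabla_\pm\partial_y\Psi$ are integrals of $v$ against bounded integrable kernels.

Thus $W-I\prec\bar s^2$, and its Lipschitz constant in $L^1(\Pi_\theta)$ is $O_\prec(\bar s)$ as long as $v\prec\bar s$. By Theorem 3.1(b), $I$ equals an expression of the form (3.2), up to $O_\prec(s^2\sqrt\tau)$. That expression has size and Lipschitz constant $O(s^2)$. This proves $W\prec\bar s^2$.

Now let $\mathsf d=\|\sigma'-\sigma\|_{L^1(\Pi_\theta)}$. There are three cases:

- If $\mathsf d=0$, the difference in (a) is negligible.
- If $\mathsf d\ge s$, use $W\prec\bar s^2\le s\sqrt\tau$.
- Otherwise $s^2\le\mathsf d\le s$, and the difference is $O_\prec(\bar s\mathsf d+s^2\sqrt\tau)=O_\prec(\sqrt\tau\,\mathsf d)$.

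Each jump of $h(\theta)$ is the jump of $\Psi$ times $\|U'\|_2^{-2}(1+O_\prec(\bar s))$. So (b) follows from Theorem 3.1(b), (3.2) and locality.

For (c), note that by (3.1), $u$ and $h$ change by $O_\prec(\bar s)$ during time $\tau$. Apply Lemma 3.2 to the cylinder functions in (3.2). The transversal gradient terms have total mass zero. The other terms have mass $4\varpi/\|U'\|_2^2=\varpi/\|\phi'\|_2^2$. ∎

**Lemma 5.2.** *Let $t_*\le TL^2$, and start from a regular configuration. Assume that, for every slack $\lambda'$ and all $t'\le t\le t_*$, we have $Y_{t',t}\prec\varepsilon^{1/8}s_{t-t'}$ on the event that the process is $\lambda'$-regular before time $t$. Then w.o.p. the process is regular on $[0,t_*]$, and*
$$h_t-S_{t-t'}h_{t'}\prec s_{t-t'}. \tag{5.4}$$
*The assumption holds if $t_*\le\varepsilon^{-1/5}$.*

*Proof.* Let $\sigma_0$ be $\lambda$-regular, and stop when $\lambda'$-regularity first fails. By Lemma 5.1(b) and Bernstein's inequality, w.o.p. $|H_{t',t}|+|Y_{t',t}|\le\lambda_0s_{t-t'}$ up to the stopping time. The slack $\lambda_0$ does not depend on $\lambda'$. This gives condition 3 with constant $C(\lambda+\lambda_0)$.

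For condition 2 in $d=2$, put $r_0=0$ and $r_j=2^{j-1}\wedge t$, and write
$$h_t=S_th_0+\sum_jS_{r_j}\big(h_{t-r_j}-S_{r_{j+1}-r_j}h_{t-r_{j+1}}\big).$$
The increment of the $j$-th term between $\theta$ and $\theta'$ is at most $C\lambda_0s2^{j/4}\min(1,2^{-j/2}|\theta-\theta'|)$. Summing gives condition 2 with constant $C(\lambda+\lambda_0)$.

For condition 1, let $\mathcal V_t$ be the supremum of its left side over both interfaces. Fix $\theta$ and a large constant $t_0$. On $[t,t+t_0]$, linearize (3.1) around $\bar U=U(x_1-h_t(\theta))$. Enlarge $\lambda_0$ so that it also serves in Theorem 3.1(c). On $|x'-\theta|\le3$, the noise contributes $O(\lambda_0\bar s)$. The nonlinear terms, $\beta$, and the variation of $h_t$ contribute $o(\bar s)$.

By (A1), the longitudinal semigroup at time $t_0$ is close to the projection onto $\bar U'$. The transversal semigroup maps functions bounded by $1$ to functions with gradient $O(t_0^{-1/2})$. Hence, on this strip, $u_{t+t_0}$ is within $Ct_0^{-1/2}\mathcal V_t+C(t_0)\lambda_0\bar s$ of a translate of $\bar U$. The height $h_{t+t_0}(\theta)$ locates that translate with the same order of accuracy.

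For $t_0$ large, we obtain $\mathcal V_{t+t_0}\le\frac12\mathcal V_t+C\lambda_0\bar s$. At intermediate times, $\mathcal V\le C(\mathcal V_t+\lambda_0\bar s)$. So the process is $C(\lambda+\lambda_0)$-regular up to and including the stopping time. Taking $\lambda'$ larger shows that w.o.p. it is never stopped. The last assertion follows from $W\prec\bar s^2$. ∎

**Ordered pairs.** For $\theta\in\Lambda'$ and $\mathfrak n\le\ell\le L/\mathfrak n^2$, define the *weight of range $\ell$*
$$\omega_{\theta,\ell}(x)=\exp\big\{-\big(|x'-\theta|+(|x_1|-L/8)_+\big)/\ell\big\}.$$
We also view it as a function on $\Lambda'$, by setting $x_1=0$. It is negligible near the second interface, and $S_r\omega\asymp\omega$ for $r\le\ell^2$.

For $\sigma\le\sigma'$ with heights $h,h'$, put
$$w=h'-h,\qquad D_\omega=\langle\omega,\sigma'-\sigma\rangle.$$
The *band* is the set $\{h(x')-C_*\le x_1\le h'(x')+C_*\}$, where $C_*$ is a constant. Let $B_\omega$ be the contribution of the band to $D_\omega$.

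**Lemma 5.3.** *Let $\sigma\le\sigma'$ be regular.*

*(a) We have $0\le w(\theta)\le C\|\sigma'-\sigma\|_{L^1(\Pi_\theta)}$. For any fixed $C_*$, the integral of $\sigma'-\sigma$ over the part of the band above a unit interval containing $\theta$ is at most $Cw(\theta)$. In particular, $B_\omega\le C\langle\omega,w\rangle\le C'D_\omega$.*

*(b) Fix $C_*$ large. As long as both processes stay regular and ordered w.o.p.,*
$$\mathbb ED_\omega(t)\le Ce^{-ct}D_\omega(0)+C\sum_{j\in\mathbb Z,\ 0\le j<t}e^{-c(t-j)}\,\mathbb EB_\omega(j).$$

*Proof.* (a) By (3.3), $u'-u$ lies between $e^{-C\tau}p_\tau(\sigma'-\sigma)$ and $e^{C\tau}\tilde p_\tau(\sigma'-\sigma)$. Both kernels have range $o(1)$. Evaluating the function $\Psi$ of $\sigma'$ at $h(\theta)$ gives $w\ge0$ and
$$\langle\psi(x_1-h(\theta))\varrho(x'-\theta),u'-u\rangle\asymp w(\theta)\wedge1 .$$
This settles the case $w(\theta)\le1$. If $w(\theta)\ge1$, condition 1 shows that the integral of $u'-u$ over the band, or over a bounded enlargement of it, is of order $w(\theta)$ per unit length near $\theta$.

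(b) Write $m_1(\sigma')-m_1(\sigma)$ as the average of $J_1(z)(\sigma'-\sigma)$ over $z$ in the segment $[\sigma,\sigma']$. Let $y$ lie outside the bands of both interfaces. By (5.1) and monotonicity, for $\tau\le r\le1$, the profile $\Phi_rz$ is within $Ce^{-cC_*}$ of one stable value on the ball of radius $C_*/2$ around $y$. There, the column sums of $Dg(\Phi_rz)$ are close to $-4(2\gamma-1)<0$. Elsewhere they are bounded.

For large $C_*$, the Feynman–Kac formula, Lemma 3.2 and (3.3) therefore give
$$\sum_x\omega(x)J_1(x,y)\le(1-c)\,\omega(y).$$
For all other $y$, this sum is at most $C\omega(y)$. Hence $\mathbb ED_\omega(1)\le(1-c)D_\omega(0)+CB_\omega(0)$. Iterate, and use (3.3) for fractional times. ∎

## 6. Couplings

For two arbitrary copies, call $x$ a *positive* discrepancy if $\sigma'_x>\sigma_x$, and a *negative* one if $\sigma'_x<\sigma_x$. The *annihilating coupling* uses common marks, with one exception. On a bond joining opposite discrepancies, $\sigma'$ uses an independent stirring clock. A ring of either clock then removes both discrepancies. Surviving discrepancies follow the labels of $\sigma$.

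Partition $\Lambda$ into *cells* with sides of order $\mathfrak n^{-4}$. A *round* is a time interval of length $\mathfrak n^{-8}$.

**Lemma 6.1.** *Run the annihilating coupling for $\mathfrak n^3$ rounds. Suppose that w.o.p., at the start of each round, every cell has at least as many positive as negative discrepancies. Then w.o.p. the copies are ordered at the end.*

*Proof.* At the start of a round, match each negative discrepancy with a distinct positive one in its cell. The difference of two matched labels is a simple random walk until the bond joining them rings, and this ring corresponds to a visit to the origin. As $d\le2$, it occurs during the round, with both labels untouched, with probability at least $c/\mathfrak n$.

In that case at least one member of the pair has been annihilated. An annihilation involves at most two pairs. By monotonicity of the updates, negative discrepancies are created at a rate at most $C$ times their number. Their expected number is therefore multiplied by at most $1-c'/\mathfrak n$ in each round. ∎

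**Lemma 6.2.** *Let $\sigma,\sigma'$ be regular. There is a product measure whose sample $\xi$ is regular w.o.p. and satisfies $h(\xi)=h(\sigma)\vee h(\sigma')+O_\prec(\bar s)$. The process started from $\xi$ can be coupled with either of the other two so as to dominate it at time $1$ w.o.p.*

*Proof.* Let $k=h(\sigma)\vee h(\sigma')$. Let $\bar u$ equal $U(x_1-k(x'))$ on $|x_1|\le L/4$, and define it in the same way around the second interface. Take $\xi$ of law $\nu_{\bar u+\lambda'\bar s}$, with $\lambda'$ a large slack.

Conditions 1 and 3, and the estimate of the height, follow from (3.6) and Lemma 3.2. Near any $\theta$, the mean profile is within $O_\prec(s)$ of a lattice translate of the fixed profile $U+\lambda'\bar s$. So, by (3.6) again, $h(\xi)=k+\text{constant}+O_\prec(s)$. This gives condition 2.

For $t\in[\frac12,1]$ and $\lambda'$ large, (5.1) gives $\Phi_t(\bar u+\lambda'\bar s)\ge\Phi_t\sigma+\bar s$. By (3.6) and Lemma 3.2, the cell averages of each process are within $O_\prec(s)$ of those of its flow. Apply Lemma 6.1 from time $1/2$, and use common marks afterwards. ∎

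The next coupling keeps the order while making the gap fluctuate. Let $\sigma\le\sigma'$ be regular, and let $I$ run over disjoint unit intervals of $\Lambda'$ with midpoints $\theta_I$. Let $k_I$ be the number of discrepancies in the box
$$Q_I=\{x:\ x'\in I,\ |x_1-h(\theta_I)|\le C_*+2\}.$$

**Lemma 6.3.** *Let $F$ be increasing. Let $\|F\|_\infty$ and the positive numbers $a_I^{\pm1}$ be bounded by a fixed power of $N$. Suppose that $\partial_zP_tF(\xi)\succ a_I$ whenever $t\le1$, $z$ is within distance $1$ of $Q_I$, and $\xi$ is regular with $\|h(\xi)-h(\sigma)\|_\infty\le1$. Then $\sigma_1$ and $\sigma'_1$ admit a coupling, ordered w.o.p., under which $A=F(\sigma_1')-F(\sigma_1)$ satisfies*
$$\mathbb E|A-\mathbb EA|\succ\Big(\sum_Ia_I^2\,(k_I\wedge s^{-1})^2\Big)^{1/2}.$$

*Proof.* At the cost of a constant factor, assume that the intervals are at mutual distance at least $10$. Assume also that either $1\le k_I\le\mathfrak n^{40}$ for all $I$, or $k_I>\mathfrak n^{40}$ for all $I$.

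Put $c_I=a_I(k_I\wedge s^{-1})$. We construct centered variables $\chi_I$ such that
$$\mathbb E[A\chi_I]\succ c_I,\qquad\sum_Ic_I\chi_I\prec\Big(\sum_Ic_I^2\Big)^{1/2}. \tag{6.1}$$
The lemma follows by evaluating $\mathbb E[(A-\mathbb EA)\sum_Ic_I\chi_I]$. Note that, by Lemma 5.2, the hypothesis on $F$ applies w.o.p. along the path of $\sigma$.

*Few discrepancies.* Use common marks. In each box, choose one label that carries a discrepancy. Follow it until it is touched, reaches distance $1$ from $Q_I$, or time $1$ arrives. Let $-\chi_I$ be the compensated count of the refreshes to $+1$ on this label up to that time.

Such a mark at $(t,z)$ lowers the martingale $\mathbb E[A|\mathcal F_t]$ by $2\partial_zP_{1-t}F(\sigma_{t-})$. The expected time for which the label is followed is bounded below. Hence $\mathbb E[A\chi_I]\succ a_I$, and $a_I\succ c_I$. The counts have no common jumps and bounded brackets, so Bernstein's inequality gives the second part of (6.1).

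*Many discrepancies.* Put $n=\lfloor\varepsilon^{-d}\mathfrak n^{-6}\rfloor$ and $j_I=\lceil\mathfrak n^{-20}(k_I\wedge s^{-1})\rceil$, so that $j_I\le\sqrt n$. Independently for each $I$, let $(B,B')$ be one step of the stationary Metropolis chain for the Binomial$(n,\frac12)$ law, with proposals $\pm j_I$. This pair is exchangeable. With probability bounded below, $B\ne B'$ and both lie within $2\sqrt n$ of $n/2$.

Order $n$ coins uniformly at random. Give the value $+1$ to the first $B$ of them for $\sigma$, and to the first $B'$ of them for $\sigma'$. Each of the two sequences is i.i.d. and fair. Use them for the first $n$ refresh marks in $Q_I$ during $[\frac12,\frac12+\mathfrak n^{-5}]$; w.o.p. there are that many marks. Then run $\mathfrak n^3$ annihilating rounds. All other marks are common. Both marginals are correct.

We check the hypothesis of Lemma 6.1. The coins of $Q_I$ create at most $j_I$ negative discrepancies. By comparison with a Yule process, w.o.p. these have at most $\mathfrak nj_I$ descendants in all, and the descendants stay within distance $1$ of $Q_I$.

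Now consider the $k_I$ labels that initially carry the discrepancies of $Q_I$. By Chernoff's bound, w.o.p. at the start of each round, every cell within distance $2$ of $Q_I$ holds at least $ck_I\mathfrak n^{-8}$ of them, untouched. At most $\mathfrak nj_I\ll k_I\mathfrak n^{-8}$ of these have been annihilated, because w.o.p. no label travels between different boxes in time $2\mathfrak n^{-5}$. So the order is restored w.o.p.

Let $\chi_I=\operatorname{sign}(B'-B)$. These variables are independent, centered and bounded, which gives the second part of (6.1). The functions $G(i)=\mathbb E[F(\sigma_1)|B=i]$ and $G'(i)=\mathbb E[F(\sigma'_1)|B'=i]$ are increasing. By exchangeability,
$$\mathbb E[A\chi_I]=\tfrac12\mathbb E|G(B')-G(B)|+\tfrac12\mathbb E|G'(B')-G'(B)|.$$

Passing from $i$ to $i+1$ raises one coin. With probability bounded below, the label that receives this coin then stays untouched and ends within distance $1$ of $Q_I$. For $|i-n/2|\le2\sqrt n$, the event $B=i$ has probability at least $c/\sqrt n$, so conditioning on it preserves w.o.p. statements. As $F$ is increasing, it follows that $G(i+1)-G(i)\succ a_I$. Thus $\mathbb E[A\chi_I]\succ a_Ij_I\succ c_I$. ∎

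## 7. Induction on scales

Let $R=\tau^{-1/50}$ and $\delta=\varepsilon^{1/4}$. We say that $\mathbf H(t_*)$ holds if, for regular initial configurations and all $t\le t_*$:

**(R)** The process is regular on $[0,t_*]$ w.o.p.

**(D)** $P_tW\prec\delta s(1+t)^{-(d+1)/4}$.

**(L)** For ordered pairs and weights of range at least $\sqrt t$,
$$\mathbb ED_\omega(t)\prec D_\omega(0),\qquad\mathbb E\langle\omega,w_t\rangle-\langle S_t\omega,w_0\rangle\prec\tau^{1/6}D_\omega(0).$$

The expectations in (L) depend only on the two marginal laws, and not on the coupling.

**Proposition 7.1.** *$\mathbf H(TL^2/R^2)$ holds.*

The proof is divided into five lemmas, in which $t_*\le TL^2/R^2$. The first uses a dyadic martingale decomposition, as in [PU].

**Lemma 7.2.** *Assume $\mathbf H(t_*)$. Then (R) holds up to time $R^2t_*$, and $Y_{t',t}\prec\delta R^2s_{t-t'}$ for $t'\le t\le R^2t_*$.*

*Proof.* By Lemma 5.2, it suffices to bound $Y$ on the event that the process is regular before time $t$. By the Markov property we may take $t'=0$. The case $t\le R^2$ is trivial.

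Let $r_*$ be the largest power of two not exceeding $t/R^2$. Put $W_v^r=\mathbb E[W(\sigma_v)|\mathcal F_{(v-r)_+}]$ for $r\ge1$, and $W_v^{1/2}=W(\sigma_v)$. Then
$$W(\sigma_v)=W_v^{r_*}+\sum_{r=1,2,4,\dots,r_*}\Xi_v^r,\qquad\Xi_v^r=W_v^{r/2}-W_v^r .$$
By (D), the first term contributes $O_\prec(\delta R^2s_t)$ to $Y_{0,t}$.

Multiply $\Xi_v^r$ by the indicator that $\sigma_{(v-r)_+}$ is regular. Given $\mathcal F_{(v-r)_+}$, it is centered, and it is $O_\prec(\delta sr^{-(d+1)/4})$ by (R) and (D).

We claim that, under this conditioning and up to a negligible error, $\Xi_v^r(\theta)$ is a function of the marks with $|x'-\theta|\le\mathfrak n^3\sqrt r$. An extra mark outside this strip changes at most two spins when it occurs. By Lemma 5.1(a), and by (L) with range $\mathfrak n\sqrt r$, its expected effect on $\Xi^r_v(\theta)$ is negligible. The claim follows from the Poincaré inequality for Poisson processes [LP, Theorem 18.7]. That inequality bounds a variance by the integrated mean square effect of adding one point.

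Hoeffding's inequality over blocks of length $\mathfrak n^3\sqrt r$ now gives
$$S_{t-v}\Xi_v^r\prec\delta s\,r^{-(d+1)/4}\big(1+(t-v)/r\big)^{-(d-1)/4}.$$
Along an arithmetic progression of times $v$ with step $r$, these terms are martingale differences. By Azuma's inequality,
$$\int_0^tS_{t-v}\Xi_v^r\,dv\prec r\cdot\delta s\,r^{-(d+1)/4}(t/r)^{(3-d)/4}\le\delta s_t .$$
There are $O(\mathfrak n)$ values of $r$. ∎

The next lemma turns the bound on the size of $P_tW$ into a Lipschitz bound.

**Lemma 7.3.** *Assume $\mathbf H(t_*)$, and let $\tau^{-1/4}\le t\le t_*$. For regular $\sigma\le\sigma'$,*
$$P_tW(\sigma')(\theta)-P_tW(\sigma)(\theta)\prec\delta\,t^{-(d+1)/2}D_{\omega^+},\qquad\omega^+=\omega_{\theta,\mathfrak n^2\sqrt t}.$$

*Proof.* Let $\ell=\sqrt t$ and $\omega=\omega_{\theta,\ell}$. Let $t_1$ be the largest multiple of $\mathfrak n^2$ below $t/2$. Fix a large $M$ and a small $\iota\in(0,a/100)$, and put
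$$\mu=\varepsilon^{-\iota},\qquad\bar w=s\,\ell^{(3-d)/2}/\mu .$$
Let $\mathcal I$ be a union of unit intervals around $\theta$, of length $C_M\mathfrak n\ell$. Choose $C_M$ so that the sites with $x'\notin\mathcal I$ contribute at most $\varepsilon^{2M}$ to $D_\omega$. For $d=1$, take $\mathcal I=\Lambda'$.

*Step 1: the coupling.* Let $\xi$ be regular, and let $z$ lie above $\mathcal I$, at bounded distance from the interface of $\xi$. Apply (L) to the pair obtained by setting the spin at $z$ to $-1$ and to $+1$. By Lemma 5.3(a), $\langle S_r\omega,w_0\rangle\ge c\varepsilon^d\omega(z)$ and $D_\omega\ge c\langle\omega,w\rangle$. The error in (L) is of smaller order. Hence
$$\partial_zP_r\langle\omega,\cdot\rangle(\xi)\ge c\,\varepsilon^d\omega(z),\qquad r\le t_1 .$$

Put $F_j=P_{t_1-j}\langle\omega,\cdot\rangle$. On each time interval $[j,j+1]$, use the coupling of Lemma 6.3, with $F=F_{j+1}$ and $a_I=\varepsilon^d\omega(\theta_I)$. On the negligible event that order or regularity fails, continue with any coupling. Then
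$$A_j=F_j(\sigma_j')-F_j(\sigma_j)$$
is a martingale. It is nonnegative w.o.p., and $A_{t_1}=D_\omega(t_1)$. Write $\mathbb E_j$ for the conditional expectation at time $j$. Let $\varsigma$ be the first multiple of $\mathfrak n^2$ at which $\max_{\mathcal I}w>\bar w$.

*Step 2: a small gap disappears.* Suppose that $w\le2\bar w$ on $\mathcal I$. We claim that the integral of $\sigma'-\sigma$ over the band above $I$ is at most
$$C(\bar w/s)\,\varepsilon^d\,(k_I\wedge s^{-1}).$$
If $k_I\ge1/s$, this is Lemma 5.3(a). If $k_I<1/s$, then $w(\theta_I)\le1$, since otherwise condition 1 and (3.3) would force $k_I\ge c\varepsilon^{-d}$. The band above $I$ then lies in $Q_I$, and the claim follows from $\bar w\ge s$.

There are $O_\prec(\ell^{d-1})$ intervals. So Lemma 6.3 and the Cauchy–Schwarz inequality give
$$\mathbb E_j|A_{j+1}-A_j|\succ\ell^{-(d-1)/2}\frac s{\bar w}\,\big(B_\omega(j)-\varepsilon^{2M}\big)_+=\frac\mu\ell\big(B_\omega(j)-\varepsilon^{2M}\big)_+. \tag{7.1}$$

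Let $j<\varsigma\wedge t_1$ be a multiple of $\mathfrak n^2$, and let $j'=j+\mathfrak n^2$. By (5.4) and condition 2, w.o.p. $w\le2\bar w$ on $\mathcal I$ throughout $[j,j']$. By (L) and Lemma 5.3(b),
$$A_j=\mathbb E_jA_{j'}\prec\mathbb E_jD_\omega(j')\prec\max_{j\le i<j'}\mathbb E_jB_\omega(i).$$
For a martingale, $\mathbb E_j|A_{i+1}-A_i|\le2\,\mathbb E_j|A_{j'}-A_j|$ when $j\le i<j'$. Thus (7.1) gives
$$\mathbb E_j|A_{j'}-A_j|\succ(\mu/\ell)A_j\qquad\text{whenever }A_j\ge\varepsilon^M .$$

A nonnegative variable $X$ of mean one satisfies $\mathbb E\sqrt X\le1-\frac18(\mathbb E|X-1|)^2$. We use one factor of $\mu$ to absorb the slack. Then, for any value of $A_j$,
$$\mathbb E_j\sqrt{A_{j'}}\le(1-\mu\ell^{-2})\sqrt{A_j}+\varepsilon^{M/2}.$$
There are at least $\ell^2/(3\mathfrak n^2)$ such blocks, and $e^{-\mu/(3\mathfrak n^2)}$ is negligible. Therefore
$$\mathbb E[A_{t_1};\,\varsigma\ge t_1]\le N^C\varepsilon^{M/2}, \tag{7.2}$$
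with $C$ independent of $M$.

*Step 3: a large gap is unlikely.* On $\{\varsigma<t_1\}$, condition 2 gives
$$\langle\omega^+,w_\varsigma\rangle\succ\bar w\,(\ell/\mu^2)^{d-1}\ge\mu^{-3}s\,\ell^{(d+1)/2}.$$
By (5.2) and (D), $\mathbb E_\varsigma w_{t_1}=S_{t_1-\varsigma}w_\varsigma+O_\prec(\delta s\ell^{(3-d)/2})$. So the same lower bound holds for $\mathbb E_\varsigma\langle\omega^+,w_{t_1}\rangle$. On the other hand, $w_{t_1}\ge0$ w.o.p., and $\mathbb E\langle\omega^+,w_{t_1}\rangle\prec D_{\omega^+}(0)$ by (L). Hence
$$\mathbb P[\varsigma<t_1]\prec\mu^3s^{-1}\ell^{-(d+1)/2}D_{\omega^+}(0). \tag{7.3}$$

*Step 4: conclusion.* Let $f=P_{t-t_1}W(\theta)$. The difference to be bounded is $\mathbb E[f(\sigma'_{t_1})-f(\sigma_{t_1})]$. By (D), the integrand is $O_\prec(\delta s\ell^{-(d+1)/2})$. By Lemma 5.1(a) and (L), it is also $O_\prec(A_{t_1})$. Use the first bound with (7.3), and the second with (7.2). Since $\iota$ and $M$ are arbitrary, the lemma follows. ∎

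**Lemma 7.4.** *Property (L) holds for $t\le\tau^{-1/3}$. Under $\mathbf H(t_*)$, it holds for $t\le R^2t_*$.*

*Proof.* By Lemmas 5.2 and 7.2, the processes stay regular. Let $D^*=\sup_{r\le t}\mathbb ED_\omega(r)$. By (5.2),
$$\mathbb E\langle\omega,w_t\rangle-\langle S_t\omega,w_0\rangle=\int_0^t\big\langle S_{t-r}\omega,\,P_rW(\sigma')-P_rW(\sigma)\big\rangle\,dr. \tag{7.4}$$
By Lemma 5.1(a), the integrand is $O_\prec(\sqrt\tau D^*)$. The times $r\le\tau^{-1/3}$ thus contribute $O_\prec(\tau^{1/6}D^*)$.

If $t>\tau^{-1/3}$, put $t_2=t/R^2\in[\tau^{-1/4},t_*]$. When $\ell'$ is at most half the range of $\omega$,
$$\int\omega(\theta')D_{\omega_{\theta',\ell'}}\,d\theta'\le C\ell'^{\,d-1}D_\omega .$$
By Lemma 7.3, the integrand of (7.4) is therefore $O_\prec(\delta D^*/r)$ for $\tau^{-1/4}\le r\le t_2$. For $r>t_2$, write $P_r=P_{r-t_2}P_{t_2}$, which gives $O_\prec(\delta D^*/t_2)$.

So (7.4) is $O_\prec((\tau^{1/6}+\delta R^2)D^*)=O_\prec(\tau^{1/6}D^*)$, and the same holds at earlier times. Lemma 5.3 then gives $D^*\prec D_\omega(0)+\tau^{1/6}D^*$. Hence $D^*\prec D_\omega(0)$, and both parts of (L) follow. ∎

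Let $\mathcal Z$ solve the stochastic heat equation on $\Lambda'$ with zero initial value and white noise of variance $s^2\varpi/\|\phi'\|_2^2$.

**Lemma 7.5.** *Suppose that (R) holds up to a time $t\in[\tau^{-1},TL^2]$. Take $n$ points $(t_i,\theta_i)$ with $t_i\le t$. If $\Theta:\mathbb R^n\to\mathbb R$ has partial derivatives of order at most three bounded by $1$, then*
$$\mathbb E\,\Theta\big((H_{0,t_i}(\theta_i)/s_t)_i\big)-\mathbb E\,\Theta\big((\mathcal Z_{t_i}(\theta_i)/s_t)_i\big)\prec n^3\sqrt\tau .$$

*Proof.* Let $\mathcal M_r$ be the vector martingale obtained by stopping the normalized stochastic integrals at time $r$. Let $Q_r$ be the bracket of its Gaussian counterpart. Both brackets have bounded total variation in each entry, and the jumps of $\mathcal M$ are $O(s)$.

Let $\Theta_r$ be the convolution of $\Theta$ with the Gaussian law of covariance $Q_t-Q_r$. By Itô's formula, the difference in question is
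$$\tfrac12\,\mathbb E\int_0^tD^2\Theta_r(\mathcal M_r):d(\langle\mathcal M\rangle-Q)_r+O(n^3s).$$
Discard the times $r\le\tau$, replace $\mathcal M_r$ by $\mathcal M_{r-\tau}$, condition on $\mathcal F_{r-\tau}$, and use Lemma 5.1(c). Each of these steps costs $O_\prec(n^3\sqrt\tau)$.

In $d=2$, it remains to replace $\mathsf c$ by a point mass. Since $\mathsf c$ is even, this changes its convolution with the heat kernel at time $r$ by $O(r^{-1/4}(1+r)^{-1})$ in $L^2$. The total cost is $O(n^2t^{-1/2})$. ∎

**Lemma 7.6.** *Under $\mathbf H(t_*)$, property (D) holds for $t\le R^2t_*$.*

*Proof.* For $t\le\varepsilon^{-1/5}$, the bound $W\prec\bar s^2$ suffices. For larger $t$, fix $\theta$ and put
$$\ell=\sqrt t/R,\qquad t'=t-\ell^2-\mathfrak n^2-1,\qquad f=\frac{P_{t-t'}W(\theta)}{\delta s\,\ell^{-(d+1)/2}},\qquad\mathcal I=\{\theta':|\theta'-\theta|\le\mathfrak n^4\ell\}.$$
By (D), $f\prec1$ on regular configurations. It suffices to show that $P_{t'}f\prec R^{-3/2}$.

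*Step 1: $f$ is nearly a function of the height.* We claim that, for regular $\xi,\xi'$,
$$f(\xi)-f(\xi')\prec\frac{\mathsf d+\bar s}{s_{\ell^2}},\qquad\mathsf d=\|h(\xi)-h(\xi')\|_{L^\infty(\mathcal I)}. \tag{7.5}$$
Compare each of them with the dominating process of Lemma 6.2, using common marks after time $1$. By (5.4), up to time $\mathfrak n^2+1$ we have $\langle\omega^+,w\rangle\prec\ell^{d-1}(\mathsf d+\bar s)$, where $\omega^+=\omega_{\theta,\mathfrak n^2\ell}$. By Lemma 5.3, $\mathbb ED_{\omega^+}(\mathfrak n^2+1)$ obeys the same bound. Lemma 7.3 at time $\ell^2$ now gives (7.5).

Note that $\bar s/s_{\ell^2}\le R^{-2}$. By inf-convolution and truncation, (7.5) provides a function $\varphi$ on $\mathbb R^{\mathcal I}$ such that
$$\|\varphi\|_\infty\prec1,\qquad\operatorname{Lip}(\varphi)\prec1/s_{\ell^2},\qquad f(\xi)=\varphi(h(\xi))+O_\prec(R^{-2}). \tag{7.6}$$
The Lipschitz constant refers to the sup norm. The last relation holds for all $\lambda$-regular $\xi$, where the slack $\lambda$ can be prescribed in advance.

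*Step 2: symmetry.* Let $k=S_{t'}h_0$, shifted by a constant of size at most $\varepsilon$ so that $p=k(\theta)\in\varepsilon\mathbb Z$. The map
$$\xi^*(x)=-\xi(2p-x_1,\,2\theta-x')$$
commutes with the dynamics and preserves regularity. It acts on heights by $h^*(\theta')=2p-h(2\theta-\theta')$. Thus $W(\theta)$ and $f$ are odd under this map. Replacing $\varphi(h)$ by $\frac12[\varphi(h)-\varphi(h^*)]$, we may assume that $\varphi$ is odd too.

*Step 3: Gaussian replacement.* By Lemma 7.2 and (7.6),
$$P_{t'}f=\mathbb E\varphi(k+H_{0,t'})+O_\prec(R^{-2}).$$
Replace $H_{0,t'}$ and $\mathcal Z_{t'}$ on $\mathcal I$ by their linear interpolations with mesh $\ell/R^4$. This uses $n\prec R^4$ points. It changes both fields by $O_\prec(R^{-2}s_{\ell^2})$: for $H$ by condition 2 and Lemma 7.2, and for $\mathcal Z$ by Gaussian tail bounds.

Mollify the resulting function of $n$ variables at scale $R^{-2}s_{\ell^2}$ in each variable. This costs $O_\prec(R^{-2})$. In units of $s_{t'}$, its derivatives of order at most three are $O_\prec(R^9)$. Since $R^{21}\sqrt\tau\le R^{-2}$, Lemma 7.5 yields
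$$P_{t'}f=\mathbb E\varphi(k+\mathcal Z_{t'})+O_\prec(R^{-2}).$$

*Step 4: only the curvature contributes.* Let $k_0$ be the affine function on $\mathcal I$ that agrees with $k$ at $\theta$ and $\theta+\varepsilon$. Then $k_0^*=k_0$, so $\mathbb E\varphi(k_0+\mathcal Z_{t'})=0$ by symmetry. In $d=1$ we have $k=k_0$, and the proof is complete.

In $d=2$, condition 2 gives $\Delta'k\prec st^{-3/4}$. Multiplying by a cutoff, we extend $k-k_0$ from $\mathcal I$ to a function $k_1$ on $\Lambda'$ with
$$\|\nabla k_1\|_2+t^{-1/2}\|k_1\|_2\prec s\,t^{-3/4}\ell^{3/2}=sR^{-3/2}.$$
The covariance of $\mathcal Z_{t'}$ is a constant multiple of $s^2\int_0^{t'}S_{2r}\,dr$, which is at least $cs^2(t^{-1}-\Delta')^{-1}$. So $k_1$ has Cameron–Martin norm $O_\prec(R^{-3/2})$. The total variation distance between the laws of $\mathcal Z_{t'}$ and $\mathcal Z_{t'}+k_1$ is at most this norm. Hence $\mathbb E\varphi(k+\mathcal Z_{t'})\prec R^{-3/2}$. ∎

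*Proof of Proposition 7.1.* Lemmas 5.1(a), 5.2 and 7.4 give $\mathbf H(\tau^{-1/3})$. By Lemmas 7.2, 7.4 and 7.6, $\mathbf H(t_*)$ implies $\mathbf H(R^2t_*\wedge TL^2R^{-2})$. Since $L$ is at most a fixed power of $R$, the number of steps is bounded independently of $N$. The accumulated losses therefore remain $\varepsilon^{-o(1)}$. ∎

## 8. Proof of Theorems 2.1 and 2.2

By passing to subsequences, we may assume that either $L\le\tau^{-10}$ or $L\ge\tau^{-10}$. In the first case $\alpha_N\to0$, and Section 4 proves Theorem 2.1(a). For Theorem 2.2, we exclude the first case by choosing $a<\kappa/20$. So let $L\ge\tau^{-10}$.

By (A2) and (3.6), a sample of $\nu^N$ is regular w.o.p., and $h_0\prec s$. By Proposition 7.1 and Lemma 7.2, the process stays regular until time $TL^2$, and
$$\sup_{t\le TL^2}\|h_t-H_{0,t}\|_\infty\prec s+\delta R^2\alpha_N .$$
Define $\zeta_t^N(\theta)=-h_{tL^2}(L\theta)/\alpha_N$, interpolated linearly in $\theta$. Under this scaling, $-\mathcal Z$ converges in law to $Z/\|\phi'\|_2$. By Lemma 7.5, the finite-dimensional distributions of $\zeta^N$ have the same limit.

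For tightness, stop $M^h$ when regularity fails. Lemma 5.1(b) and the Burkholder–Rosenthal inequality give, for every $p\ge2$,
$$\|H_{0,t}(\theta)-H_{0,t'}(\theta')\|_{L^p(\mathbb P)}\le C_p\,s\,\big(1+|t-t'|+|\theta-\theta'|^2\big)^{(3-d)/4}.$$
After rescaling, Kolmogorov's criterion applies to the interpolation of $H$ from a space-time grid of mesh of order one. Within a grid cell, $h$ oscillates by $O_\prec(s)$, by (5.4) and condition 2. This is $o(\alpha_N)$. The convergence of $\zeta^N$ follows.

Finally, let $f$ be supported in $|x_1|\le L/4$. Apply (3.6) over the last $\tau$ units of time, and then condition 1 and (5.4). This gives
$$\big\langle f,\ \sigma_{tL^2}-U(x_1-h_{tL^2}(x'))\big\rangle\prec\bar s\|f\|_1+s\|f\|_2 .$$
Here $\bar s\le\tau^3(\alpha_N\wedge1)$. Taking for $f$ the indicators of unit cubes completes the proof of Theorem 2.2.

Taking $f(x)=\widehat F(x_1,x'/L)$ and using (A2), we get
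$$X_t^N(F)=\frac1{\alpha_N}\int F(\vartheta,\theta)\big[\phi(\vartheta+\alpha_N\zeta_t^N(\theta))-\phi(\vartheta)\big]\,d\vartheta\, d\theta+o(1)$$
in probability. Both parts of Theorem 2.1 now follow from the convergence of $\zeta^N$. ∎

## Appendix A. The reaction–diffusion equation

Let $g_0(u)=2(2\gamma-1)u-2\gamma^2u^3$ and $u_*=\sqrt{2\gamma-1}/\gamma$. Then $U(x)=-u_*\tanh(\sqrt{2\gamma-1}\,x)$ solves $U''+g_0(U)=0$, and $g_0'(\pm u_*)=-4(2\gamma-1)$.

**(A1)** The operator $\mathcal A=\partial^2+g_0'(U)$ on $\mathbb R$ has simple top eigenvalue $0$, with eigenfunction $\mathbf e$, and a spectral gap. Moreover,
$$\|e^{t\mathcal A}f-\langle f,\mathbf e\rangle\mathbf e\|_\infty\le Ce^{-ct}\|f\|_\infty .$$

This is the classical linear stability of the bistable front; see [H, Section 5.4] and [BDP]. For each fixed $t>0$, the bound also holds for the lattice operator $\Delta_1+Dg(U)$, with an extra error $o(1)\|f\|_\infty$. This follows from the Duhamel series and the local limit theorem.

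**(A2)** Let $U_L=2\rho^K-1$, and let $\mathcal A_L=\partial^2+g_0'(U_L)$ on $L\mathbb T$. Then:

- $U_L(L/2-x)=U_L(x)$, and $U_L-U=O(e^{-cL})$ on $[-L/4,L/4]$.
- $\mathcal A_L$ has two eigenvalues of size $O(e^{-cL})$, and the rest of its spectrum lies below $-c$.
- The spectral projection of these two eigenvalues is within $O(e^{-cL})$ of the projection onto the span of the copies of $\mathbf e$ centered at $0$ and $L/2$.
- The positive ground state $\psi_0$, normalized by $\max\psi_0=1$, is bounded below on $\{g_0'(U_L)\ge0\}$, uniformly in $L$.

Results of this kind are due to Carr and Pego [CP]; see also [F24, Appendix B]. We recall the argument for our potential.

The first integral is $(U_L')^2=\gamma^2(u_*^2-U_L^2)^2-E_L$. The period is of order $\log(1/E_L)$, so $E_L\le e^{-cL}$. Gronwall's lemma compares $U_L$ with $U$ on $|x|\le c'L$, and monotonicity extends the comparison to $|x|\le L/4$.

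The two cut-off copies of $\mathbf e$ are therefore zero modes of $\mathcal A_L$ up to $O(e^{-cL})$. A partition of unity on scale $L$, together with the gap in (A1), shows that the quadratic form of $\mathcal A_L$ is at most $-c\|\cdot\|_2^2$ on a subspace of codimension two. The min–max principle then gives the spectral statements.

Finally, $\psi_0$ has the reflection symmetry of $U_L$. At a maximum point of $\psi_0$ we have $g_0'(U_L)\ge-Ce^{-cL}$, so this point is at bounded distance from $0$ or $L/2$. Harnack's inequality gives the last statement.
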